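\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\title{A power saving in the parity problem for irreducible cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every irreducible integral binary cubic form $f$ we prove that $\sum_{|x|,|y|\le N}\mu(f(x,y))\ll_f N^{2-\delta}$, with $\delta>0$ absolute. The bound is unconditional, and it holds uniformly over convex sets and lattice cosets.
\end{abstract}
\maketitle

\section{Introduction}

Let $f\in\Z[x,y]$ be a cubic form, irreducible over $\Q$. A conjecture of Chowla predicts that $\mu(f(x,y))$ has mean zero. Helfgott \cite{He} proved it in the form
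\begin{equation}\label{old}
\sum_{|x|,|y|\le N}\mu(f(x,y))\ll N^2\,\frac{(\log\log N)^4(\log\log\log N)^\epsilon}{\log N}.
\end{equation}
He obtained the same saving on convex sets and lattice cosets that retain a proportion $(\log N)^{-A}$ of the square.

We prove that there is an absolute $\delta>0$ such that
\[
\sum_{(x,y)\in S\cap L}\mu(f(x,y))\ll_f N^{2-\delta}
\]
for every convex $S\subset[-N,N]^2$ and every lattice coset $L$. Thus both the saving and the permitted sparsity become powers of $N$. The full statement, which includes the Liouville function, is in \S5. On the Riemann hypothesis for Hecke $L$-functions, smoothed sums are $O(N^{7/4+\epsilon})$; see \S6.

\subsection{Background}
The proof of \eqref{old} rests on the work of Heath-Brown \cite{HB} and of Heath-Brown and Moroz \cite{HBM} on prime values of $f$. So does the later work of Lachand \cite{La} on more general multiplicative functions. We know of no improvement on \eqref{old} in the literature.

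The values of $f$ are norms of ideals in a cubic field, and have size $N^3$. The linear estimates of \cite{HB,HBM} treat divisors of norm below $N^2$. The bilinear estimates treat factorizations in which one factor has norm strictly between $N$ and $N^{3/2}$. Two configurations escape: three factors of norm about $N$, and two of norm about $N^{3/2}$. They have been bounded by sieves, which save only a fixed power of $\log N$.

A power saving also calls for a zero-free half-plane. OpenAI \cite{OA} established one for Hecke characters of finite order over $\Q(\sqrt{-3})$. Cureton and Thorner, and Liu \cite{Liu}, have extended this to all number fields. See \cite{Cr} for an account, which also reports work of Rubinstein and Restrepo Borrero on infinity type $\pm1$ over $\Q(\sqrt{-3})$. We need characters of infinite order over a cubic field, so we prove what we need in \S3. The method of that proof is entirely that of \cite{OA}. We only carry it out over a ring of $\Sigma$-integers, with arbitrary test functions.

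\subsection{Closing the gaps}
We regard the pairs $(x,y)$ as the elements of trace zero in a cubic field, and detect the trace by the circle method. (Leung and Pandey \cite{LP} treat the divisor sum of a quartic form in a related way.)

For three equal factors, Heath-Brown's identity lets us assume that two of the variables are smooth. The exponential sum is then barely too large on the minor arcs. This is good enough for Jutila's circle method \cite{Ju} to replace the minor arcs by fractions with inert prime denominators, where Gauss sums save a power.

For two equal factors, the trace condition says that two vectors $\alpha,\beta\in\Z^3$ of equal length are orthogonal. We fix the image of $\beta$ in $\mathbb P^2(\F_p)$, for an auxiliary prime $p$, before applying Cauchy's inequality. This confines $\beta$ to a lattice of index $p^2$ and $\alpha$ to one of index $p$. The problem becomes unbalanced at no cost, and a variant of Heath-Brown's bilinear argument applies.

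\section{Notation}

\subsection{Ideals}
Let $K$ be a cubic field with ring of integers $\mathcal O$ and different $\mf d$. We write $\Nm$ for the norm, $\mu_K$ for the M\"obius function on ideals, and $*$ for Dirichlet convolution. Functions of ideals vanish on non-integral ideals. The letter $\mf c$ denotes a fractional ideal from a fixed finite set. Its dual under the trace form is $\mf c^*=\mf c^{-1}\mf d^{-1}$. For $\xi\in K_\R=K\otimes\R$, let $|\xi|$ be the largest absolute value of a conjugate.

\subsection{Lattices and weights}
A \emph{lattice coset} is a coset of a subgroup of finite index in $\Z^2$. In a plane lattice of covolume $\Delta$ and minimum $\lambda$, the numbers of vectors and of primitive vectors of length at most $X$ are respectively
\begin{equation}\label{lat}
O(1+X/\lambda+X^2/\Delta)\quad\text{and}\quad O(1+X^2/\Delta).
\end{equation}

A \emph{weight} on $\mf c$ of \emph{scale} $X$ and \emph{complexity} $H\ge2$ is a function $\Psi(\xi)=W(\xi/X)\Pi(\xi)$ of the following kind. The factor $\Pi$ is bounded by $1$ and periodic modulo $q\mf c$ for an integer $q\le H$. The factor $W$ is smooth and supported where $|x|,|x^{-1}|\le H$, and its derivatives of order $j$ are $O_j(H^j)$.

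By a smooth partition of unity for the action of $\mathcal O^\times$, a sum over the ideals of norm $\asymp X^3$ in a class can be written as a sum over $\beta\mf c^{-1}$, $\beta\in\mf c$, against a weight of scale $X$ and bounded complexity.

\subsection{Shorthand}
We write $e(t)=e^{2\pi it}$, and $\|\cdot\|$ for the distance to the nearest integer point. Implied constants may depend on $K$, $f$ and $\epsilon$. In \S\S4--5 and in postulate (b) below, constants in exponents are absolute.

\section{Postulates}

\subsection{Statements}
We isolate two facts about the zeros and the M\"obius function of $K$. Both are proved in this section, and only the second is used in \S4.
\begin{enumerate}
\item[(a)] For every unitary Hecke character $\chi$ of $K$, of finite or infinite order, $L(s,\chi)\ne0$ when $\Re s>11/12$.
\item[(b)] Let $\mu_J$ be the restriction of $\mu_K$ to the norms in an interval $J\subset[1,M]$. Let $g$ be a finitely supported function of ideals, and $\Psi$ a weight on $\mf c$ of scale $X\ge1$ and complexity $H$. Then
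\[
\sum_{\xi\in\mf c}(g*\mu_J)(\xi\mf c^{-1})\Psi(\xi)\ll H^{O(1)}X^\epsilon M^{11/12+\epsilon}\sum_{\mf a}|g(\mf a)|.
\]
\end{enumerate}

\subsection{Verification}
The notation introduced here is local to this subsection.

\subsubsection{From (a) to (b)}
By the usual Borel--Carath\'eodory and three circles argument, (a) gives
\begin{equation}\label{mob}
\sum_{\Nm\mf b\le M}\mu_K(\mf b)\chi(\mf b)\ll C(\chi)^\epsilon M^{11/12+\epsilon}.
\end{equation}
Here $\chi$ is any unitary Hecke character modulo $q$, and $C(\chi)$ is $q$ times its archimedean conductor.

Let $q$ be the period of $\Psi$. Write $\xi\mf c^{-1}=\mf{ub}$ with $\mf u\mid q^\infty$ and $(\mf b,q)=1$. There are $O((HX)^\epsilon)$ choices of $\mf u$. For each, choose a local generator of $\mf{cu}$ at $q$, so that $\Psi$ becomes a function on $K_\R^\times\times(\mathcal O/q)^\times$. Sum it over $\mathcal O^\times$, apply Fourier inversion on the quotient, and detect the ideal class by characters. This gives
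\begin{equation}\label{exp}
\sum_{(\xi)=\mf{cub}}\Psi(\xi)=\int c_{\mf u}(\chi)\chi(\mf b)\,d\chi .
\end{equation}
The integral stands for a sum over Hecke characters modulo $q$, together with an integral over their twists by $\Nm^{it}$. Integration by parts gives $\int|c_{\mf u}(\chi)|C(\chi)\,d\chi\ll H^{O(1)}$. For each factorization $\mf u=\mf u_1\mf u_2$, the sum over $\mf b$ against $\chi$ splits into a sum involving $g$, which we bound trivially, and a sum covered by \eqref{mob}. This proves (b).

\subsubsection{Residue symbols}
Let $F=K(e^{2\pi i/12})$ and $\varpi=\chi\circ\Nm_{F/K}$. Then $L(s,\varpi)$ is the product of $L(s,\chi)$ and other Hecke $L$-functions of $K$, none of which has a pole in $\Re s<1$. So it suffices to prove (a) for $\varpi$.

Take a finite set $\Sigma$ of places of $F$ containing the infinite places and those dividing $6$, the discriminant or the conductor of $\varpi$. Take it so large that the ring $\mf o$ of $\Sigma$-integers is principal. Then $\mf o$ is a lattice in $F_\Sigma=\prod_{v\in\Sigma}F_v$, self-dual for the standard character $\psi$. Put $|x|=\prod_{v\in\Sigma}|x|_v$, so that $|n|=\#(\mf o/n)$. A sum over $(n)$ runs over one generator of each non-zero ideal, and so do divisor sums.

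The \emph{class} of $x$ is its image in the finite group $F_\Sigma^\times/F_\Sigma^{\times6}$. Let $\chi_n(u)=(u/n)_6$ be the sextic residue symbol. By reciprocity, $\chi_n(m)/\chi_m(n)$ depends only on the classes of the coprime elements $m,n$. For squarefree $n$ put
\[
\gamma_j(n)=|n|^{-1/2}\sum_{a\bmod n}\chi_n(a)^j\psi(a/n).
\]
Let $\gamma=\gamma_2$ on squarefree elements and $\gamma=0$ elsewhere. For coprime $m,n$ we have $\gamma_j(mn)=\chi_m(n)^j\chi_n(m)^j\gamma_j(m)\gamma_j(n)$. Hence, up to a root of unity depending on the classes,
\begin{equation}\label{tw}
\gamma(kn)=\gamma(k)\gamma(n)\chi_n(k)^4 .
\end{equation}

It also follows that $\gamma_1\gamma_2/\gamma_3$ is multiplicative. At a prime it is a normalized Jacobi sum. By Weil's theorem \cite{W1} and the Hasse--Davenport relation, it is $\mu$ times a unitary Hecke character unramified outside $\Sigma$. The quadratic Gauss sum $\gamma_3(n)$ depends only on the class of $n$, by the product formula for the Weil index \cite{W2}. Since $\gamma_{-1}=\ol{\gamma_1}$, we conclude that $\mu\gamma_{-1}$ is $\gamma$ times a fixed character of $F_\Sigma^\times$ and a unimodular function of the class.

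For coprime squarefree $n_1,n_2$ put
\[
\mathcal A(u)=\mu(n_1)\mu(n_2)\ol{\chi_{n_1}(u)}\chi_{n_2}(u),\qquad
\mathcal P(h)=\gamma(n_1)\ol{\gamma(n_2)}\chi_{n_1}(h)\ol{\chi_{n_2}(h)} .
\]
For even Schwartz--Bruhat $\Phi$ and $z\in F_\Sigma^\times$, Poisson summation now gives
\begin{equation}\label{poi}
\sum_{u\in\mf o}\Phi\Big(\frac uz\Big)\mathcal A(u)=\frac{|z|\,\omega(n_1,n_2)}{|n_1n_2|^{1/2}}\sum_{h\in\mf o}\widehat\Phi\Big(\frac{hz}{n_1n_2}\Big)\mathcal P(h).
\end{equation}
Here $\omega$ is a fixed unitary character times a unimodular function of the classes. The same formula holds with $\mathcal A,\mathcal P$ exchanged and $\omega$ conjugated.

We fix $\Phi\ge0$ with $\widehat\Phi$ compactly supported and $\Phi\ge1$ on a large compact set. By the unit theorem, every ideal of norm at most $|z|$ has a generator $u$ with $\Phi(u/z)\ge1$. Conversely, an ideal has $O((\log(2+|z|))^{\#\Sigma})$ generators with $u/z$ in a fixed compact subset of $F_\Sigma$.

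A \emph{test function} is an element of $C_c^\infty(F_\Sigma^\times)$. A family of them is \emph{bounded} if it has a common compact support, a common level at the finite places, and uniformly bounded derivatives of each order. All estimates below are uniform over bounded families. The test function $U$ may change from line to line, and in particular it absorbs functions of the class. By Fourier series, the members of a bounded family in two variables can be written as $\sum_jc_jU_j(x_1)U_j'(x_2)$ with $c_j\ll j^{-2}$, where the $U_j,U_j'$ form a bounded family independent of the member. This is how we separate variables.

\subsubsection{The theta function}
Put $\tau(nb^3)=\gamma(n)|b|^{1/2}$ for squarefree $n$, and $\tau=0$ on all other elements.

\begin{lem}\label{vor}
Let $U$ be a test function, $y\in F_\Sigma^\times$, $c\in\mf o\setminus\{0\}$ and $a\bar a\equiv1\bmod c$. Then
\begin{multline*}
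\sum_n\tau(n)\psi\Big(\frac{an}c\Big)U\Big(\frac ny\Big)\\
=\ol{\chi_c(a)}^{\,2}|y|^{1/2}\Big(\varkappa\Big|\frac y{c^2}\Big|^{1/3}+\sum_{m\ne0}\frac{\tau(m)}{|m|^{1/2}}\psi\Big(\frac{-\bar am}c\Big)U^\sharp\Big(\frac{my}{c^2}\Big)\Big).
\end{multline*}
Here $\varkappa=O(1)$ and $U^\sharp$ depend only on $U$ and the classes of $c,y$. The function $U^\sharp$ has bounded level at the finite places. For every $j$, it and its invariant derivatives are
\begin{equation}\label{gauge}
\ll_j\prod_{v\in\Sigma}|x|_v^{1/4}(1+|x|_v)^{-j}.
\end{equation}
\end{lem}
\begin{proof}
We quote the cubic theta representation of Kazhdan and Patterson \cite[Corollary I.3.6, Theorem I.4.2, \S II.2]{KP}. We use the threefold cover $\widetilde G$ of $GL_2$ with twisting parameter $2$. On this cover the scalars are central, and the theta representation has a unique Whittaker model at each $v\notin\Sigma$. Let $n(t)$, $d(x)$, $w$ be the standard lifts of the upper unipotent matrix, of $\mathrm{diag}(x,1)$ and of the Weyl element. The theta functions with trivial central character that are unramified outside $\Sigma$ form a representation of $\widetilde G(F_\Sigma)$, and satisfy
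\begin{align*}
\varphi(n(t)g)&=\varphi_0(g)+\sum_{m\ne0}\tau(m)|m|^{-1/2}\psi(mt)W_\varphi(d(m)g),\\
\varphi(n(a/c)g)&=\ol{\chi_c(a)}^{\,2}\,\varphi(n(-\bar a/c)d(c^{-2})wg).
\end{align*}
The Whittaker function $W_\varphi$ is non-zero if $\varphi$ is, and $\varphi_0(d(x^3)g)=|x|\varphi_0(g)$. The second line is automorphy under $SL_2(\mf o)$, with Kubota's symbol as multiplier. The normalization is that of the complex conjugate of Patterson's function; cf.\ \cite{Pa} and \cite[\S5]{DR}. The leading exponent at each place is $1/3$, so $W_\varphi(d(x)w)$ obeys \eqref{gauge}, continuously in $\varphi$.

Replacing $\varphi$ by $\int\phi(t)\varphi(\cdot\,n(t))\,dt$ multiplies $W_\varphi(d(x))$ by $\widehat\phi(x)$ and $\varphi_0(d(x))$ by $\widehat\phi(0)$. Using finitely many translates of one $\varphi$ and a partition of unity, we can therefore arrange that $W_\varphi(d(x))$ is any prescribed test function and that $\varphi_0(d(x))=0$. Take $g=d(1/y)$. The cocycles that arise are Hilbert symbols, hence functions of the classes. Prescribing $|x|^{1/2}U(x)$ times the appropriate function of the class gives the formula.
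\end{proof}

From now on $D$ is large, all norms are at most a fixed power of $D$, and $\preceq$ means $\ll_\epsilon D^\epsilon$. For $y\in F_\Sigma^\times$ write $X=|y|$, and put
\[
A_u(y)=\sum_{n}\mu(n)\ol{\chi_n(u)}U(n/y),\qquad P_h(y)=\sum_n\gamma(n)\chi_n(h)U(n/y).
\]
Let $T_h(y)$ be $P_h(y)$ with $\tau$ in place of $\gamma$. These sums run over $\mf o$, and are empty unless $X\gg1$. Multiplying $u$ or $h$ by a unit only changes $U$ by a function of the class.

\begin{lem}\label{T}
We have $\sum_{(h):|h|\le Y}|T_h(y)|^2\preceq XY+Y^2+X^{5/3}Y^{1/4}$.
\end{lem}
\begin{proof}
By reciprocity we may replace $\chi_n(h)$ by $\chi_h(n)$. Write $(h)=(h_1h_2)$ with $h_1$ squarefree, $h_2$ squarefull and $(h_1,h_2)=1$. Let $r$ be the radical of $h_2$. Expand
\[
\chi_{h_1}(n)=\frac{\gamma_1(h_1)}{|h_1|^{1/2}}\sum_{a_1\bmod h_1}\ol{\chi_{h_1}(a_1)}\psi\Big(\frac{a_1n}{h_1}\Big),\qquad
\chi_{h_2}(n)=\sum_{a/c}\rho(a/c)\psi\Big(\frac{an}c\Big).
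\]
Here $a/c$ runs over the $|r|$ reduced fractions modulo $\mf o$ with $c\mid r$, and $\sum|\rho|^2\le1$. Apply Lemma \ref{vor} with denominator $h_1c$.

Consider the terms with $\varkappa$. If a prime $p$ divides $h$ exactly $j$ times, $1\le j\le3$, then $p$ divides every denominator that occurs. The sum over the numerator modulo $p$ is then a complete sum of $\ol{\chi_p}^{\,j+2}$, which vanishes. For the other $O(Y^{1/4})$ ideals $(h)$, these terms contribute $\ll X^{5/6}\sum_{c\mid r}|c|^{-1/6}\preceq X^{5/6}$ to $T_h$.

In the remaining terms the sum over $a_1$ is a Gauss sum of the quadratic character $\chi_{h_1}^3$. Apply Cauchy's inequality in $a/c$ and replace $-\ol{ah_1^2}$ by $a$. The squared modulus of these terms is then at most
\[
X\sum_{a/c}\Big|\sum_{m\ne0}\frac{\tau(m)}{|m|^{1/2}}\chi_{h_1}(m)^3\psi\Big(\frac{am}c\Big)U^\sharp\Big(\frac{my}{h_1^2c^2}\Big)\Big|^2 .
\]
Fix $h_2$ and $a/c$, and sum over $|h_1|\asymp Y_1$. Choose the generators $h_1$ in a dilate of a fixed compact subset of $F_\Sigma^\times$, fix their class, and remove $h_1$ from $U^\sharp$ by Sobolev's inequality. Write $m=nb^3$, so that $\tau(m)|m|^{-1/2}=\gamma(n)|n|^{-1/2}|b|^{-1}$, and use Minkowski's inequality in $(b)$. By \eqref{gauge}, the sum of $|U^\sharp|$ over the associates of $n$ is bounded, and it is negligible unless $|nb^3|\preceq Y_1^2|r|^2/X$.

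The quadratic large sieve of Goldmakher and Louvel \cite{GL} states that, with $h_1$ and $n$ squarefree,
\[
\sum_{(h_1):|h_1|\le Y_1}\Big|\sum_{(n):|n|\le M}\lambda_n\chi_{h_1}(n)^3\Big|^2\ll(Y_1M)^\epsilon(Y_1+M)\sum|\lambda_n|^2 .
\]
Since $Y_1\ll Y/|h_2|$ and $|r|\le|h_2|^{1/2}$, the total is
\[
\preceq\sum_{(h_2)}X|r|\Big(\frac Y{|h_2|}+\frac{Y^2|r|^2}{X|h_2|^2}\Big)\preceq XY+Y^2.\qedhere
\]
\end{proof}

\subsubsection{Descent}
\begin{lem}\label{ms}
Fix $\vartheta>0$. If $X\le D$ and $H\ge D^\vartheta X$, then $\sum_{(u):|u|\le H}|A_u(y)|^2\preceq HX$.
\end{lem}
\begin{proof}
Let $Z=D^\eta$, where $\eta$ is a small constant multiple of $\vartheta$. The claim is empty for $X\le1/Z$. We assume it for $X\le X_0$ and deduce it for $X\le ZX_0$. A bounded number of such steps suffices.

\emph{Step 1.} Let $X\le X_0$ and $H\ge D^\vartheta X$. For any $g\ne0$ and any bounded family $V_u$ of test functions in two variables, we claim that
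\begin{equation}\label{s1}
\sum_{(u):|u|\ll H}\Big|\sum_{\substack{(n_1,n_2)=1\\(n_1n_2,g)=1}}\mathcal A(u)V_u\Big(\frac{n_1}y,\frac{n_2}y\Big)\Big|\preceq HX.
\end{equation}
Separate the variables, and detect $(n_1,n_2)=1$ by a M\"obius sum over $k\mid(n_1,n_2)$. This leaves products of two sums $A_u(y/k)$, restricted to $(n,gk)=1$. Such a restricted sum equals $\sum_{l\mid(gk)^\infty}\ol{\chi_l(u)}A_u(y/kl)$, which has $\preceq1$ non-zero terms. By Cauchy's inequality and the hypothesis, each $k$ contributes $\preceq HX/|k|$. This proves \eqref{s1}.

\emph{Step 2.} Let $e\mid g$, $Y\ge1$, $H\ge D^\vartheta X$ and $H\gg|e|X^2/Y$. We claim that, even if $U$ depends on $k$,
\begin{equation}\label{s2}
\sum_{(k):|k|\ge X/X_0}\ \sum_{(h):|h|\le Y}|P_{hk^4e^5g^6}(y/k)|^2\preceq YH .
\end{equation}
Majorize the sum over $h$ by $\Phi(h/z)$ with $|z|=Y$, and open the square. Write the two variables as $ln_1,ln_2$ with $(n_1,n_2)=1$, and use \eqref{tw}. Detect $(h,l)=1$ by a M\"obius sum over $e'\mid(h,l)$, and apply \eqref{poi} from $\mathcal P$ to $\mathcal A$. This produces a factor $\ll Y|kl|/X$ and a sum over $|u|\ll|e'|X^2/(|kl|^2Y)$.

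The terms $u=0$ require $n_1,n_2$ to be units, and contribute $\preceq YX$. In the other terms the character attached to $n_1$ is
\[
\chi_{n_1}\big((kl)^4e'\big)\ol{\chi_{n_1}(eu)}=\ol{\chi_{n_1}(u')},\qquad u'=eu(kl)^2/e',
\]
and $|u'|\ll|e|X^2/Y\ll H$. As $kl\mid u'$, each ideal $(u')$ arises $\preceq1$ times. For $L\le|kl|<2L$, choose the generators $l$ so that all the $kl$ lie in one dilate of a fixed compact subset of $F_\Sigma^\times$. Then \eqref{s1} applies at the scale $X/L\le X_0$, and bounds this range by $\preceq(YL/X)(HX/L)$. This proves \eqref{s2}.

\emph{Step 3.} Now let $X\le ZX_0$ and $H\ge D^\vartheta X$. Majorize the sum in the lemma by $\Phi(u/z)$ with $|z|=H$. Open the square and extract the greatest common divisor $g$ of the two variables. Detect $(u,g)=1$ by a sum over $e\mid(u,g)$, and apply \eqref{poi}. The terms $h=0$ contribute $\preceq HX$. In the others, separate the variables, detect their coprimality by a sum over $k$, and use \eqref{tw} and Cauchy's inequality. They contribute
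\[
\preceq\sum_{(g)}\sum_{e\mid g}\frac{H|g|}{|e|X}\sum_{(k)}\ \sum_{(h):|h|\le Y}|P_{h'}(y/gk)|^2,\qquad h'=hk^4e^5g^6,\quad Y\asymp\frac{|e|X^2}{|g|^2H}.
\]
It suffices to bound the sum over $k,h$ by $\preceq YH\asymp|e|X^2/|g|^2$. For $|gk|\ge Z$ this is \eqref{s2}, with $y/g$ in place of $y$.

Let $|gk|<Z$ and $y'=y/gk$. We have $T_{h'}(y')=\sum_{(b)}|b|^{1/2}\chi_b(h')^3P_{h'}(y'/b^3)$. Truncated M\"obius inversion gives
\[
|P_{h'}(y')|\preceq\sum_{(b):|b|\le Z}|b|^{1/2}|T_{h'}(y'/b^3)|+\sum_{(b):|b|>Z}|b|^{1/2}|P_{h'}(y'/b^3)| .
\]
For the second sum, apply \eqref{s2} with $y/gb^3$ and $H/|b|^3$ in place of $y$ and $H$. Its $\ell^2$ norm in $(k,h)$ is $\preceq\sum_{(b)}|b|^{-1}(YH)^{1/2}\preceq(YH)^{1/2}$. In the first sum $|h'|\ll Z^{O(1)}XD^{-\vartheta}$. By Lemma \ref{T} it contributes $\preceq Z^{O(1)}X^2D^{-\vartheta/4}$. This is at most $X^2/Z^2\ll YH$ if $\eta/\vartheta$ is small enough.
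\end{proof}

Take $X=D$ and $H=D^{1+\vartheta}$. For primes with $|p|\asymp H^{1/6}$ we have $A_{p^6}(y)=A_1(y)+O(DH^{-1/6})$. Lemma \ref{ms} therefore gives $|A_1(y)|^2\preceq DH^{5/6}+D^2H^{-1/3}$. As $\vartheta$ is arbitrary, $A_1(y)\ll D^{11/12+\epsilon}$ for every test function.

The value $\varpi((n))$ is given by a character of $F_\Sigma^\times$. A partition of unity for $\mf o^\times$ thus yields
\[
\sum_{(n)}\mu(n)\varpi((n))V(|n|/D)\ll D^{11/12+\epsilon}\qquad\text{for all }V\in C_c^\infty(0,\infty).
\]
By Mellin transformation, $1/L(s,\varpi)$ is holomorphic in $\Re s>11/12$. This proves (a).

\section{Proof}

Let $N$ be large. Let $\Psi$ be a weight on $\mf d^{-1}$ of scale $N$, period $q$ and complexity $H\le N^{\delta_1}$, where $\delta_1$ is a small absolute constant. We write $X\lessapprox Y$ for $X\ll_\epsilon H^{O(1)}N^\epsilon Y$. Put
\[
S_g(t)=\sum_{\xi\in\mf d^{-1}}g(\xi\mf d)\Psi(\xi)e(t\Tr\xi),\qquad r(t)=\min_{k\ge1}\max(k,N\|kt\|).
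\]
The set of $t\in\R/\Z$ with $r(t)\le R$ has measure $O(R^2/N)$.

A function of ideals has \emph{size} $X$ if it is $\lessapprox1$ and is supported on norms $\asymp X^3$. It is \emph{smooth} if it is $V(\Nm\mf a/X^3)$ for a fixed $V\in C_c^\infty(0,\infty)$. When $\xi$ is written as a product of two or three variables, we may \emph{separate} them in $\Psi(\xi)$, by Fourier inversion and by fixing residue classes modulo $q$. Up to a negligible error, this costs a factor $\lessapprox1$ and leaves weights of complexity $\lessapprox1$.

\begin{lem}\label{I}
Let $g=a*b$, where $a$ has size $D$ and $b$ is smooth. Then $S_g(t)\lessapprox(N/r(t))^3+D^3$. In particular, $\int_{r(t)>R}|S_g(t)|\,dt\lessapprox N^2/R+D^3$.
\end{lem}
\begin{proof}
Write each ideal in the support of $a$ as $\alpha\mf c^{-1}$, with all conjugates of $\alpha$ of size $\asymp D$. Then $\xi=\alpha\beta$, where $\beta$ runs over $\mf c^*$ against a weight of scale $N/D$ and complexity $\lessapprox1$. The sum over $\beta$ is $\lessapprox(N/D)^3$. By Poisson summation it is negligible unless $\dist(qt\alpha,\mf c)\lessapprox D/N$.

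In that case each of the three coordinates $n$ of $q\alpha$ in a basis of $\mf c$ gives a vector $(n,N(nt-m))$ of length $\lessapprox D$, for some $m\in\Z$. These vectors lie in a lattice of covolume $N$ and minimum $\asymp r(t)$, and one of them is non-zero. By \eqref{lat} there are $\lessapprox(D/r(t)+D^2/N)^3$ such $\alpha$. This proves the first claim. The second follows on dividing the range of $r(t)$ dyadically.
\end{proof}

\begin{lem}\label{III}
Let $\kappa$ be small. Let $g=a*b*c$, where $b,c$ are smooth and the three factors have sizes $A,B,C=N^{1/3+O(\kappa)}$. Then, for $R\le N^{1/4}$,
\[
\int_{r(t)>R}S_g(t)\,dt\lessapprox N^2/R+N^{27/14+O(\kappa)} .
\]
\end{lem}
\begin{proof}
Put $D=AB$ and $Q=N^{4/7}$. Let $p$ run over the primes in $(Q,2Q]$ that are inert in $K$. By Chebotarev's theorem, $L=\sum_p(p-1)\gg Q^2/\log Q$. Fix $\phi\in C_c^\infty(\R)$ equal to $1$ on $[-3,3]$, and define
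\[
I(t)=\frac1L\sum_p\sum_{j=1}^{p-1}\sum_{n\in\Z}\phi\Big(\frac n{HN}\Big)e\big(n(t-j/p)\big).
\]
The mean of $I$ is $1$. Its other Fourier coefficients are $O(Q/L)$, since a non-zero $n\ll HN$ is divisible by $O(1)$ of our primes. Hence $\|1-I\|_2\lessapprox N^{1/2}/Q=N^{-1/14}$.

If $r(t)\le N/D$, then $\|kt\|\le1/D$ for some $k\le N/D$. Since $\|kj/p\|\ge1/2Q$, we get $\|t-j/p\|\gg D/QN\ge N^{-0.95}$. So $I(t)$ is negligible there, and
\[
\int_{r>R}S_g=\int_{R<r\le N/D}S_g+\int_{r>N/D}S_g\,(1-I)+\int_0^1S_gI+O(1).
\]
By Lemma \ref{I}, the first two terms are $\lessapprox N^2/R+D^3N^{-1/14}$. As $|\Tr\xi|\le3HN$ on the support of $\Psi$, the third is $L^{-1}\sum_{p,j}S_g(j/p)$. It remains to show, for each $p$, that
\begin{equation}\label{ff}
\frac1{p-1}\sum_{j=1}^{p-1}S_g(j/p)\lessapprox N^{27/14+O(\kappa)} .
\end{equation}

After separating variables we may replace $S_g(t)$ by
\[
\sum_{\alpha,\beta,\gamma}a_\alpha\Psi_2(\beta)\Psi_3(\gamma)e(t\Tr\alpha\beta\gamma).
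\]
The variables lie in $\mf c_1,\mf c_2,\mf c_3$, where $\mf c_1\mf c_2\mf c_3=\mf d^{-1}$. We have $a_\alpha\lessapprox1$ and $0<|\alpha|\ll A$, and $\Psi_2,\Psi_3$ are weights of scales $B,C$. Reduce to $\F=\mathcal O/p=\F_{p^3}$, with character $\psi(z)=e(\Tr z/p)$. The variables are non-zero and too small to be divisible by $p$.

Let $F_i$ be the push-forward of $\Psi_i$ to $\F$, and $\widehat F_i(u)=\sum_zF_i(z)\psi(-uz)$. Fourier inversion gives
\[
\sum_{\beta,\gamma\in\F}F_2(\beta)F_3(\gamma)\psi(j\alpha\beta\gamma)=p^{-3}\sum_{u,v\in\F}\widehat F_2(u)\widehat F_3(v)\psi\Big(\frac{-uv}{j\alpha}\Big).
\]
Since $F_2(0)=F_3(0)=0$, the terms with $uv=0$ add up to $-p^{-3}\widehat F_2(0)\widehat F_3(0)$. They contribute $\lessapprox N^3/Q^3$ to \eqref{ff}.

For the other terms, the kernel $\sum_j\psi(-w/j\alpha)$ is a convolution operator on $\F^\times/\F_p^\times$. Its eigenvalues are Gauss sums over $\F$, so its norm is at most $p^{3/2}$. These terms therefore contribute
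\begin{equation}\label{gs}
\ll p^{-5/2}\|a^\natural\|_2\|d^\natural\|_2 .
\end{equation}
Here $a^\natural$ and $d^\natural$ are the push-forwards to $\F^\times/\F_p^\times$ of $a_\alpha$ and of $\widehat F_2(u)\widehat F_3(v)$, the latter under $(u,v)\mapsto uv$.

The number of pairs of vectors in $\Z^3\cap[-X,X]^3$ that are non-zero and proportional modulo $p$ is $O(X^3+X^6/p^2)$. Indeed, if the ratio is $j$, each pair of coordinates lies in the lattice $y'\equiv jy\bmod p$. Shortest vectors $v_j$ of these lattices are distinct. By \eqref{lat} the count is $\ll\sum_j(X/|v_j|+X^2/p)^3$, which gives the assertion. Taking $X\asymp A$, we get $\|a^\natural\|_2\lessapprox N^{1/2+O(\kappa)}$.

We have $\widehat F_2(u)\lessapprox B^3$. By Poisson summation, $\widehat F_2(u)$ is negligible unless $qu$ is the reduction of some $u'\in\mf c_2^*$ with $|u'|\lessapprox Q/B$. The same holds for $\widehat F_3$, with $C$ in place of $B$. Thus $|u'v'|\lessapprox Q^2/BC=N^{10/21+O(\kappa)}$, and each value of $u'v'$ occurs $\lessapprox1$ times. The count above gives $\|d^\natural\|_2\lessapprox N^{2+6/7+O(\kappa)}$. So \eqref{gs} is $\lessapprox N^{-10/7+1/2+20/7+O(\kappa)}$, which proves \eqref{ff}.
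\end{proof}

We turn to the bilinear estimate. For $b:\Z^3\to\mathbb C$ write $\widehat b(\theta)=\sum_\beta b(\beta)e(-\theta\cdot\beta)$.

\begin{lem}\label{II}
There is an absolute constant $C_0$ with the following property. Let $R\ge2$, $B\le RA$ and $R^{C_0}A\le B^2$. Let $b:\Z^3\to\mathbb C$ be bounded by $1$ and supported on $|\beta|\asymp B$. Suppose that
\begin{equation}\label{unif}
\widehat b(\theta)\ll B^3R^{-C_0}\quad\text{whenever }\|k\theta\|\le R^{C_0}/B\text{ for some }1\le k\le R^{C_0}.
\end{equation}
Then
\[
\sum_{\alpha\in\Z^3,\ |\alpha|\asymp A}\Big|\sum_{\alpha\cdot\beta=0}b(\beta)\Big|\ll A^2B^2R^{-1/2}\log B .
\]
\end{lem}
\begin{proof}
\emph{Primitive vectors.} For primitive $\alpha$, the lattice $\alpha^\perp\subset\Z^3$ has covolume $|\alpha|$. Apply \eqref{lat}, fixing the shorter of the two primitive parts first. We find $O(A^2B^2/(g_1g_2)^2)$ orthogonal pairs with contents $g_1,g_2$. So we may discard the pairs with $\max(g_1,g_2)>R$.

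For $g_2\le R$, the restriction of $b(g_2\beta)$ to primitive $\beta$ satisfies \eqref{unif} with $B/g_2$ and $C_0/4$ in place of $B$ and $C_0$. To see this, detect primitivity by a M\"obius sum over $d\mid\beta$. Bound the terms $d>R^{C_0/4}$ trivially, and use additive characters modulo $dg_2$ for the rest. It is thus enough to treat primitive $\alpha$ and $\beta$, with the hypothesis $B\le RA$ relaxed to $B\le R^2A$.

\emph{The auxiliary prime.} Choose a prime $p\in(R^{13},2R^{13}]$, and put
\[
G=pA/B,\qquad V=B^2/pA\ge R .
\]
For $P\in\mathbb P^2(\F_p)$, let $\Lambda_P\subset\Z^3$ be the preimage of the line $P$. It has index $p^2$, and its dual is $\Lambda_P^*=p^{-1}\{h:h\cdot P\equiv0\bmod p\}$. Each primitive $\beta$ lies in exactly one $\Lambda_P$. Let $b_P$ be the restriction of $b$ to $\Lambda_P$.

Only $O(p^2/R)$ points $P$ have $h\cdot P\equiv0$ for some $0<|h|<R^4$. They account for $O(B^3/R)$ vectors $\beta$, each orthogonal to $O(A^2/B)$ primitive $\alpha$. We discard them. For the remaining $P$, the minimum of $\Lambda_P^*$ is at least $R^4/p\ge R^2/G$.

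Each $\alpha$ is orthogonal to $p+1$ points $P$. By two applications of Cauchy's inequality, it suffices to prove for each remaining $P$ that
\begin{equation}\label{goal}
\sum_{\alpha:\ \alpha\cdot P\equiv0}\Big|\sum_{\beta\in\alpha^\perp\cap\Lambda_P}b_P(\beta)\Big|^2\ll\frac{AB}p\cdot\frac{B^3}{p^2R}\log B .
\end{equation}

\emph{Bases.} The lattice $\alpha^\perp\cap\Lambda_P$ has covolume $p|\alpha|$. Take a reduced basis $\beta_1,\beta_2$; it determines $\pm\alpha$. At the cost of the factor $\log B$ we may suppose that $|\beta_i|\asymp U_i$, where $U_1U_2\asymp pA$. Then $\beta=m\beta_1+n\beta_2$, with $(m,n)$ in the set $\mathcal V$ of coprime pairs satisfying $m^2U_1^2+n^2U_2^2\asymp B^2$. By \eqref{lat}, $\#\mathcal V\ll V$. By positivity it is enough to bound
\[
E=\sum_{\beta_1,\beta_2\in\Lambda_P}e^{-\pi|\beta_1|^2/U_1^2-\pi|\beta_2|^2/U_2^2}\Big|\sum_{(m,n)\in\mathcal V}b_P(m\beta_1+n\beta_2)\Big|^2 .
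\]
Put
\[
\Theta_U(\theta)=\sum_{\beta\in\Lambda_P}e^{-\pi|\beta|^2/U^2}e(\theta\cdot\beta)=\frac{U^3}{p^2}\sum_{\lambda\in\Lambda_P^*}e^{-\pi U^2|\theta-\lambda|^2}\ge0 .
\]
With integrals over $(\R/\Z)^3$, we have
\[
E=\iint\widehat b_P(\theta)\ol{\widehat b_P(\theta')}\sum_{(m,n),(m',n')\in\mathcal V}\Theta_{U_1}(m\theta-m'\theta')\Theta_{U_2}(n\theta-n'\theta')\,d\theta\,d\theta' .
\]
The kernel is non-negative and symmetric. Hence $E\le\int|\widehat b_P|^2\mathcal K$, where $\mathcal K(\theta)$ is the integral of the kernel over $\theta'$.

That integration imposes $m'\beta_1+n'\beta_2=0$. Thus $(\beta_1,\beta_2)=(n'\gamma,-m'\gamma)$ with $\gamma\in\Lambda_P$, and
\[
\mathcal K(\theta)=\sum_{(m,n),(m',n')\in\mathcal V}\Theta_{G'}\big((mn'-m'n)\theta\big),\qquad G'=\frac{U_1U_2}{(m'^2U_1^2+n'^2U_2^2)^{1/2}}\asymp G .
\]
The determinant $d=mn'-m'n$ is $O(V)$. For fixed $(m',n')$ it takes each value $O(1)$ times. Let $\sigma=R/G$, so that the minimum of $\Lambda_P^*$ is at least $R\sigma$. Then $\Theta_{G'}(d\theta)\ll G^3/p^2$, and this bound improves by a factor $R$ unless $d$ lies in
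\[
\mathcal D=\{d\ll V:\dist(d\theta,\Lambda_P^*)\le\sigma\}.
\]
Since $V^2G^3/p^2=AB/p$, we obtain
\begin{equation}\label{ker}
\mathcal K(\theta)\ll\frac{AB}p\Big(\frac1R+\frac{\#\mathcal D}V\Big).
\end{equation}

\emph{Spacing.} If the elements of $\mathcal D$ are more than $R$ apart, then $\#\mathcal D\ll V/R$. Otherwise $\Delta=\dist(k\theta,\Lambda_P^*)\le2\sigma$ for some $1\le k\le R$. We have $\dist(jk\theta,\Lambda_P^*)=|j|\Delta$ whenever $|j|\Delta\le R\sigma/2$. So any $R\sigma/2\Delta$ consecutive terms of a progression modulo $k$ include $O(\sigma/\Delta)$ elements of $\mathcal D$. Therefore $\#\mathcal D\ll V/R+k\sigma/\Delta$. This is $O(V/R)$ unless $\Delta\le R^2\sigma/V=R^3/B$.

The exceptional $\theta$ satisfy $\|pk(\theta+\lambda)\|\le pR^3/B$ for all $\lambda\in\Lambda_P^*$. They form a set of measure $\ll R^{O(1)}B^{-3}$. On this set $\widehat b_P(\theta)\ll B^3R^{-C_0/4}$, because $\widehat b_P(\theta)$ is the average of $\widehat b(\theta+\lambda)$ over $\Lambda_P^*/\Z^3$. Finally, $\int|\widehat b_P|^2\ll B^3/p^2$. By \eqref{ker},
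\[
E\ll\frac{AB}p\Big(\frac{B^3}{p^2R}+B^3R^{O(1)-C_0/2}\Big).
\]
This gives \eqref{goal} when $C_0$ is large.
\end{proof}

\begin{prop}\label{P}
There is an absolute $\delta_1>0$ such that, if $H\le N^{\delta_1}$ and $\mf e$ is an integral ideal of norm at most $H$, then
\[
\sum_{\xi\in\mf d^{-1},\ \Tr\xi=0}\mu_K(\xi\mf d\mf e^{-1})\Psi(\xi)\ll N^{2-\delta_1}.
\]
\end{prop}
\begin{proof}
Fix absolute constants $c_0,\kappa,\rho,\delta_1>0$, with $c_0$ small and each of the others small in terms of those before it. The sum is $\int_0^1S_{g_0}$, where $g_0=1_{\{\mf e\}}*\mu_K$. Let $\mf M=\{t:r(t)\le N^\rho\}$, and let $\mf m$ be its complement. For $t\in\mf M$, the function $\Psi(\xi)e(t\Tr\xi)$ is a weight of complexity $O(HN^\rho)$. So postulate (b) gives $\int_{\mf M}|S_{g_0}|\lessapprox N^{7/4+O(\rho)}$.

On $\mf m$ we use Heath-Brown's identity \cite{HB0}. For ideals of norm at most $U^4$,
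\[
\mu_K=\sum_{j=1}^4(-1)^{j-1}\binom4j\,\mu_{[1,U]}^{*j}*1^{*(j-1)} .
\]
Take $U\asymp(HN)^{3/4}$. Divide the M\"obius factors into dyadic intervals, and the factors $1$ into smooth dyadic pieces. Then $g_0$ becomes a combination of $\lessapprox1$ convolutions $g$. It suffices to prove $\int_{\mf m}S_g\lessapprox N^{2-\rho}$ for each.

Let the M\"obius factors of $g$ have norms $\asymp N^{m_i}$ ($i\le4$), and the smooth factors norms $\asymp N^{s_i}$, where $s_1\ge s_2\ge s_3$. An absent factor has exponent $0$. We have $m_i\le3/4+\kappa$, and we may assume that the exponents add up to $3+O(\delta_1)$.

If $s_1\ge1+\kappa$, apply Lemma \ref{I} with $D^3\lessapprox N^{2-\kappa}$. If $s_1<1+\kappa$ and $s_1+s_2\ge2-2\kappa$, apply Lemma \ref{III}.

In the remaining case $m_1+\dots+m_4+s_3\ge1+\kappa$. We claim that some of these five exponents have a sum $s\in[1+\kappa,3/2+2\kappa]$. If their total is at most $3/2+\kappa$, take all of them. Otherwise $s_3\le3/4$. Add them in decreasing order until $1+\kappa$ is reached. If this takes two terms, then $s\le3/2+2\kappa$. If it takes more, the last term is less than $(1+\kappa)/2$, so $s<3(1+\kappa)/2$. This proves the claim. Since $s_3\le1+O(\delta_1)$, one of the chosen exponents is an $m_i\ge(s-1)/8$.

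Write $\xi=\alpha\beta$, where $\beta\in\mf c$ carries the chosen factors and $\alpha\in\mf c^*$ the others, and separate the variables. In dual bases $\Tr\alpha\beta=\alpha\cdot\beta$. We have $|\beta|\asymp B=N^{s/3}$, and after a dyadic division $|\alpha|\asymp A=N^{1-s/3+O(\delta_1)}$.

Put $R=N^{c_0(s-1)}$. Then $B^2/A=N^{s-1+O(\delta_1)}\ge R^{C_0}$. The inequality $B\le RA$ is clear if $s\le5/4$, and otherwise follows from $B/A\le N^{2\kappa}\le N^{c_0/4}$. For $\theta$ as in \eqref{unif}, postulate (b) shows that the coefficient $b$ of $\beta$ satisfies
\[
\widehat b(\theta)\lessapprox R^{O(1)}B^3N^{-(s-1)/96}.
\]
As $c_0$ is small, \eqref{unif} holds. Lemma \ref{II}, applied to $b$ divided by a factor $\lessapprox1$, gives $\int_0^1S_g\lessapprox N^{2-c_0\kappa/2}$. Postulate (b) also gives $\int_{\mf M}|S_g|\lessapprox N^{2-\kappa/96+O(\rho)}$. Subtracting, we obtain $\int_{\mf m}S_g\lessapprox N^{2-\rho}$.
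\end{proof}

\section{Conclusion}

Let $\nu$ be a multiplicative function with $|\nu|\le1$ and $\nu(p)=-1$ for every prime $p$. Examples are $\mu$, the Liouville function $\lambda$, and $(-1)^{\omega(n)}$. Put $\nu(-n)=\nu(n)$, and let $\nu$ vanish at $0$ and at non-integers.

\begin{main}
There is an absolute constant $\delta>0$ with the following property. Let $f\in\Z[x,y]$ be a cubic form, irreducible over $\Q$, and let $\nu$ be as above. For every $N\ge1$, every convex $S\subset[-N,N]^2$ and every lattice coset $L$,
\[
\sum_{(x,y)\in S\cap L}\nu(f(x,y))\ll_fN^{2-\delta},\qquad
\sum_{\substack{(x,y)\in S\cap L\\ \gcd(x,y)=1}}\nu(f(x,y))\ll_fN^{2-\delta}.
\]
\end{main}
\begin{proof}
Let $\theta$ be a root of $f(x,1)$, and $K=\Q(\theta)$. Choose $\omega\in K^\times$ with $\Tr\omega=\Tr\omega\theta=0$, and put $\xi=\omega(x-\theta y)$. After multiplying $\omega$ by an integer, this maps $\Z^2$ onto a subgroup of finite index in the trace-zero part of $\mf d^{-1}$. Moreover $\Nm(\xi\mf d)=k|f(x,y)|$ for a fixed positive integer $k$.

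Let $T=N^{\delta_1/2}$. If the index of $L$ exceeds $T$, then $\#(S\cap L)\ll N^2/T$ by \eqref{lat}. Otherwise, among elements of trace zero, the image of $L$ is cut out by a condition of period $O(T)$.

Smooth the indicator function of $S$ at distance $N/T$, and cut it off smoothly at that distance from the real lines on which $f$ vanishes. This changes $O(N^2/T)$ terms. Extend it smoothly off the plane $\Tr\xi=0$. The first sum becomes
\[
\sum_{\Tr\xi=0}G(\xi\mf d)\Psi(\xi)+O(N^2/T),\qquad G(\mf a)=\nu(\Nm\mf a/k),
\]
where $\Psi$ is a weight of scale $N$ and complexity $O(T)$.

Write $G=h*\mu_K$, so that $h=G*1$ and $h(\mf e)\ll(\Nm\mf e)^\epsilon$. The function $h$ factors over the rational primes, and $1+\nu(p)=0$. So $h(\mf e)=0$ unless the part of $\Nm\mf e$ prime to $k$ is squarefull.

Distinct elements of $\mf e\mf d^{-1}$ are at distance $\gg(\Nm\mf e)^{1/3}$ from each other. Hence $O(N^2(\Nm\mf e)^{-2/3})$ of them have trace zero and $0<|\xi|\ll N$. The ideals with $\Nm\mf e>T$ therefore contribute $O(N^2T^{-1/7})$. By Proposition \ref{P}, the others contribute $O(TN^{2-\delta_1})$. This proves the first bound with $\delta=\delta_1/14$.

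For the second, detect coprimality by a M\"obius sum over $d\mid(x,y)$. The set $L\cap d\Z^2$ is empty or a lattice coset. Use the first bound for $d\le N^{\delta/2}$ and the trivial bound $O(N^2/d^2)$ for larger $d$. Then halve $\delta$.
\end{proof}

\section{Final remarks}

The value of $\delta$ given by our proof is very small, and we have not computed it. For $\nu=\mu$ one expects the bound $N^{1+\epsilon}$, which we cannot prove even conditionally. The Riemann hypothesis does give a respectable exponent.

\begin{prop}
Assume the Riemann hypothesis for the unitary Hecke characters of $K$. Let $w\in C_c^\infty(\R^2)$ be supported where $f\ne0$. Then
\[
\sum_{x,y}\nu(f(x,y))\,w(x/N,y/N)\ll_{f,w,\epsilon}N^{7/4+\epsilon}.
\]
\end{prop}
\begin{proof}
As in \S5, the sum is $\sum_{\Tr\xi=0}G(\xi\mf d)\Psi(\xi)$. Now $\Psi$ has bounded complexity, and we take its period $q$ to be a multiple of $k$. Let $Q=N^{1/2}$, and fix a non-zero $\phi\ge0$ in $C_c^\infty(1,2)$. The identity of Duke, Friedlander and Iwaniec \cite{DFI} reads
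\[
1_{n=0}\sum_{d\ge1}\phi(d/Q)=\sum_{d\mid n}\big(\phi(d/Q)-\phi(|n|/dQ)\big).
\]
So it suffices to prove $\sum_\xi G(\xi\mf d)\Psi_d(\xi)\ll N^{7/4+\epsilon}$ for each $d\ll Q$, where
\[
\Psi_d(\xi)=\Psi(\xi)\,1_{d\mid\Tr\xi}\,\big(\phi(d/Q)-\phi(|\Tr\xi|/dQ)\big).
\]

Expand $\Psi_d$ as in \eqref{exp}, to the modulus $dq$. Its periodic factor is invariant under multiplication by integers that are prime to $d$ and $\equiv1\bmod q$. Hence only $O(d^{2+\epsilon})$ characters of $(\mathcal O/dq)^\times$ occur. Its smooth factor has $j$-th derivatives $O((Q/d)^j)$ and bounded radial derivatives. Thus $c_{\mf u}(\chi)$ is negligible outside a set of measure $\ll d^2(Q/d)^2N^\epsilon=Q^2N^\epsilon$.

The support of $\Psi_d$ has density $O(1/Q)$, so Parseval's identity gives $\int|c_{\mf u}|^2\ll N^\epsilon\Nm\mf u/Q$. By Cauchy's inequality, $\int|c_{\mf u}|\ll N^\epsilon(Q\,\Nm\mf u)^{1/2}$.

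Finally $G(\mf{ub})=G(\mf u)\nu(\Nm\mf b)$, and $\nu\circ\Nm$ is the convolution of $\mu_K$ with a function supported on squarefull norms. The Riemann hypothesis therefore bounds each sum over $\mf b$ by $O(N^\epsilon(N^3/\Nm\mf u)^{1/2})$. The total is $O(Q^{1/2}N^{3/2+\epsilon})$.
\end{proof}

We have treated neither reducible cubic forms nor forms of higher degree. For an irreducible quartic there are two trace conditions, and we have no substitute for Lemmas \ref{III} and \ref{II}.

\end{document}
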